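\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bbA}{{\mathbb A}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbF}{{\mathbb F}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\fr}{{\mathfrak r}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fm}{{\mathfrak m}}
\DeclareMathOperator{\Gal}{Gal}
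\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Kum}{Kum}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\SL}{SL}

\title[Sufficiency of transcendental obstructions]{Sufficiency of transcendental Brauer--Manin obstructions on a singular K3 surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E/\bbQ$ be an elliptic curve with complex multiplication by the ring of integers of $\bbQ(\sqrt{-11})$ and let $X=\Kum(E\times E)$. For a set of primes $\ell$ of density $1/8$, we prove that the points of $X$ over the ring class field of conductor $\ell$ are dense in the Brauer--Manin set, and that this set is cut out by transcendental classes of order $\ell$. This proves Skorobogatov's conjecture for one K3 surface over infinitely many number fields, with obstructions of arbitrarily large prime order.
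\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth, projective, geometrically integral variety over a number field $k$. A class $\cA\in\Br(X)$ can be evaluated at a point $x_v\in X(k_v)$, which gives an invariant $\inv_v\cA(x_v)\in\bbQ/\bbZ$. For $B\subset\Br(X)$, write
\[X(\bbA_k)^B=\Bigl\{(x_v)_v\in X(\bbA_k)\ \Big|\ \sum_v\inv_v\cA(x_v)=0\textrm{ for all }\cA\in B\Bigr\}.\]
Manin observed that global reciprocity confines the closure of the rational points to the \emph{Brauer--Manin set}:
\begin{equation}\label{eq:BM}
\overline{X(k)}\subset X(\bbA_k)^{\Br(X)}.
\end{equation}
Skorobogatov has conjectured that~\eqref{eq:BM} is an equality for every K3 surface, see~\cite[Conjecture~14.3.12]{CTS}.

The conjecture needs the transcendental classes, meaning those outside $\Br_1(X)=\ker(\Br(X)\to\Br(\bar X))$. Obstructions to weak approximation given by such classes were found in~\cite{Wit, IS, Newton}, among other places. Alaa Tawfik and Newton~\cite{TN} studied Kummer surfaces of products of elliptic curves over $\bbQ$ with complex multiplication by the same maximal order. They obtained obstructions from classes of order $\ell\in\{3,5,7\}$ by showing that these classes take every possible value on the $\ell$-adic points. Larger primes do not occur for these surfaces over $\bbQ$, but they do occur over ring class fields~\cite{Newton}. All of these results bound $\overline{X(k)}$ from above. They leave open whether the obstruction that has been found is the only one.

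Lower bounds are harder to come by. Swinnerton-Dyer~\cite{SD} proved $2$-adic density for three diagonal quartics, and Pannekoek~\cite{Pan} proved $p$-adic density on a Kummer surface for all $p>7$ with $p\equiv 3\pmod 4$. Konstantinou, Navone and Spencer~\cite{KNS} have recently proved $p$-adic density on $\Kum(E\times E)$ for every $p$ when $E$ is the curve $y^2=x^3-x$, and for all large $p$ when $E/\bbQ$ is a non-CM curve with a rational point of order $2$. For the other non-CM curves they obtain simultaneous density at a specially constructed infinite set of primes. No Brauer--Manin condition intervenes in these theorems. Over global fields of characteristic $2$ the analogue of the conjecture is false, by work of Valloni~\cite{Val}.

In this paper we determine the closure of the rational points, at all places at once, in the presence of transcendental obstructions of unbounded order. Throughout, $K=\bbQ(\sqrt{-11})$ and $E$ is the elliptic curve
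\[y^2+y=x^3-x^2-7x+10,\]
which has conductor $121$ and complex multiplication by $\cO=\cO_K$. We let $X=\Kum(E\times E)$ be the minimal desingularisation of $(E\times E)/\{\pm1\}$. It is a singular K3 surface, that is, it has geometric Picard rank $20$.

\begin{theorem}\label{thm:main}
Let $\ell\equiv1\pmod{12}$ be a prime that is inert in $K$ and let $k$ be the ring class field of $K$ of conductor $\ell$. Then $X(k)$ is dense in $X(\bbA_k)^{\Br(X_k)}$.
\end{theorem}

These primes are $13, 61, 73, 109,\dots$, and they have density $1/8$. The field $k$ has degree $2(\ell+1)$ over $\bbQ$ and has a single place $\lambda$ above $\ell$. Our second result describes the closure explicitly.

\begin{theorem}\label{thm:closure}
With $\ell$ and $k$ as in Theorem~\ref{thm:main}, there is a subgroup $B\cong(\bbZ/\ell\bbZ)^2$ of $\Br(X_k)$ with $B\cap\Br_1(X_k)=0$ such that
\begin{enumerate}
\item\label{it:surj} the evaluation map $\ev\colon X(k_\lambda)\to\Hom(B,\bbQ/\bbZ)$ is surjective;
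\item\label{it:closure} writing $N=\ev^{-1}(0)$, we have
\[\overline{X(k)}=X(\bbA_k)^B=N\times\prod_{v\neq\lambda}X(k_v).\]
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:main} follows at once from Theorem~\ref{thm:closure} and~\eqref{eq:BM}.

\begin{remark}
\begin{enumerate}
\item Classes of order prime to $\ell$ give no obstruction on $X_k$. Their evaluation is constant at $v\ne\lambda$ by Theorem~\ref{thm:closure}. It is constant at $\lambda$ because the K3 surface $X$ has good reduction there, see~\cite[\S2]{CTSgood}. So classes of order divisible by $\ell$ are needed to describe $\overline{X(k)}$.
\item The congruence $\ell\equiv 1\pmod{12}$ serves only to ensure that $\ell\geq7$ and that the places of $k$ above $3$ have odd residue degree.
\item The surface $X$ has obvious rational points, so our results say nothing about the Hasse principle. We also do not determine the closure of $X(\bbQ)$.
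\end{enumerate}
\end{remark}

Several ingredients of the proof have precedents. Elliptic fibrations are used to propagate rational points in~\cite{BT1, SD}, and Inose's pencil is used in this way in~\cite{KW}. Pannekoek~\cite{Pan} exploits procyclic groups of local points, as we do in Lemma~\ref{lem:inert}. Bogomolov and Tschinkel~\cite{BT2} cover the points of a Kummer surface over a finite field by rational curves. Orbits of automorphism groups in $p$-adic discs are studied in~\cite{CJ}, and our degree-by-degree construction of shears is in the spirit of~\cite{Anick}. The idea of distinguishing torsors by their ramification, which appears in Lemma~\ref{lem:nonzero}, comes from~\cite{IS} and~\cite[\S7.2]{TN}.

\subsection*{Outline of the paper}
Section~\ref{sec:prelim} recalls facts on complex multiplication and defines $B$. In Section~\ref{sec:geom} we construct automorphisms of $X$ from triangles of rational curves. We do the same for a second Kummer surface $X'$, which dominates $X$. In Section~\ref{sec:indep} we show that points on the resulting rational curves can be approximated simultaneously, even when different curves are used at different places. Section~\ref{sec:tame} shows that, away from $\lambda$, these curves on $X$ and $X'$ account for all local points. The surface $X'$ is needed because the automorphisms of $X$ are defined over $K$, and cannot enlarge the field generated by the reduction of a point. In Section~\ref{sec:wild} we bring the points of $X(k_\lambda)$ to a normal form and identify the one remaining invariant with the transcendental obstruction. The proof is completed in Section~\ref{sec:proof}.

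\subsection{Notation}
The prime $\ell$ and the field $k$ are always as in Theorem~\ref{thm:main}. We put $\alpha=(1+\sqrt{-11})/2$, so that $\cO=\bbZ[\alpha]$ and $\alpha\bar\alpha=3$. The ring $\cO$ is Euclidean and $2$ is inert in it. For an ideal $\fn$ of $\cO$, we write $\Delta(\fn)$ for the kernel of $\SL_2(\cO)\to\SL_2(\cO/\fn)$. It surjects onto $\SL_2(\cO/\fn')$ whenever $\fn'$ is coprime to $\fn$.

The quadratic twist of $E$ by $d$ is denoted by $E^d$, and $[P,Q]$ is the point of a Kummer surface given by a pair $(P,Q)$. Over any field $F\supset K$, every point of $X(F)$ off the exceptional curves is of the form $[P,Q]$ with $P,Q\in E^d(F)$ for some $d\in F^\times$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Complex multiplication}\label{sec:CM}

We use the following standard facts, for which see~\cite{Cox},~\cite[Chapter~13]{Lang} and~\cite[Chapter~II]{Sil}.

We have $j(E)=-2^{15}$. At a prime $\fp\neq(\sqrt{-11})$ of $K$, the curve $E$ has good reduction and inertia acts on $E[\fp]$ through a surjection onto $(\cO/\fp)^\times$. If $\fp$ is split, the reduction is ordinary and its Frobenius endomorphism generates $\fp$. If $\fp$ is inert, the reduction is supersingular. Since $\cO^\times=\{\pm1\}$, a quadratic twist of $E$ has good supersingular reduction at $(\sqrt{-11})$.

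The Artin map identifies $\Gal(k/K)$ with the cyclic group $(\cO/\ell)^\times/\bbF_\ell^\times$ of order $\ell+1$, and $\Gal(\bar k/k)$ acts on $E[\ell]$ by scalars in $\bbF_\ell^\times$. Hence there is an isogeny $E'\to E$ of degree $\ell$ over $k$ which is given over $\bbC$ by $\bbC/\cO'\to\bbC/\cO$, where $\cO'=\bbZ+\ell\cO$. We have $k=K(j(E'))$. At a place $v$ of $k$ above a split prime, Deuring's theorems say that the reduction of $E'$ has endomorphism ring $\cO'$ and that the conjugates of $j(E')$ have distinct reductions. In particular,
\begin{equation}\label{eq:Deuring}
j(E')\textrm{ generates the residue field at $v$, and }j(E')\not\equiv j(E)\pmod v.
\end{equation}

The $2$-division polynomial $4x^3-4x^2-28x+41$ of $E$ is irreducible modulo $3$. So $K(E[2])/K$ is a cyclic cubic extension, unramified at $\ell$. By the next lemma it is linearly disjoint from $k$. Thus $\Gal(\bar k/k)$ acts on $E'[2]\cong E[2]$ through a group of order $3$.

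\begin{lemma}\label{lem:split}
The extension $k/K$ is totally ramified at $\ell$ and unramified elsewhere. Inert primes $p\neq\ell$ split completely in $k/K$. The places above $11$ have residue degree $2$ and the places above $3$ have odd residue degree.
\end{lemma}

\begin{proof}
The first sentence is class field theory. The residue degree above a prime $(\varpi)\ne(\ell)$ of $K$ is the order of $\varpi$ in $(\cO/\ell)^\times/\bbF_\ell^\times$. This is $1$ for $\varpi\in\bbZ$ and $2$ for $\varpi=\sqrt{-11}$. The elements $\alpha,\bar\alpha$ have norm $3$, which is a square modulo $\ell$, so they are squares in $\cO/\ell$. As $\ell+1\equiv2\pmod4$, their classes have odd order.
\end{proof}

\subsection{Evaluation maps}

Let $\End(E[\ell])^-$ be the group of endomorphisms $\varphi$ of $E[\ell]$ such that $\varphi a=\bar a\varphi$ for all $a\in\cO$. It is isomorphic to $(\bbZ/\ell\bbZ)^2$, its non-zero elements are invertible, and it is fixed by $\Gal(\bar k/k)$. A construction of Skorobogatov and Zarhin~\cite[Theorem~2.4, \S3]{SZ} gives a homomorphism
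\[\End(E[\ell])^-\to\Br(X_k),\qquad\varphi\mapsto\cA_\varphi,\]
which remains injective modulo $\Br_1(X_k)$, see~\cite[Corollary~2.5, \S2.2]{TN}. We let $B$ be its image. For a place $v$ of $k$ and points $P,Q\in E^d(k_v)$ not killed by $2$, the same references give
\begin{equation}\label{eq:cup}
\cA_\varphi([P,Q])=\chi_P\cup\varphi_*\chi_Q\in\Br(k_v).
\end{equation}
Here $\chi_P,\chi_Q\in\mathrm H^1(k_v,E^d[\ell])$ are the Kummer classes, and the cup product is formed with the Weil pairing.

\begin{lemma}\label{lem:zero}
The elements of $B$ vanish on $X(k_v)$ for $v\neq\lambda$. Hence $X(\bbA_k)^B=N\times\prod_{v\ne\lambda}X(k_v)$.
\end{lemma}

\begin{proof}
All infinite places of $k$ are complex. At a finite place $v\neq\lambda$, the curve $E^d$ has potentially good reduction, so its component group has order at most $4<\ell$. The classes $\chi_P$ and $\varphi_*\chi_Q$ are therefore unramified and their cup product is zero. The lemma follows from~\eqref{eq:cup} and continuity.
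\end{proof}

\section{Lines, triangles and automorphisms}\label{sec:geom}

Put $X'=\Kum(E'\times E)$. To treat $X$ and $X'$ together, let $(E^*,\cO^*)$ be either $(E,\cO)$ or $(E',\cO')$, and put $A=E^*\times E$ and $Y=\Kum(A)$. All curves and automorphisms constructed in this section are defined over $k$, and over $K$ when $Y=X$, except for the exceptional curves above non-zero points.

\subsection{Construction of automorphisms}

We have $A(\bbC)=\bbC^2/\Lambda$ with $\Lambda=\cO^*\oplus\cO$. Thus $\Aut(A)$ contains $\Delta(\ell)$, and it contains $\SL_2(\cO)$ if $Y=X$. For $T\in A[2]$, let $\Theta_T$ be the exceptional curve above $T$, and put $\Theta=\Theta_0$. No other exceptional curve is defined over $k$. A point of $\Theta_T$ is a tangent direction, which we describe by its slope in $\bbP^1$.

For $\delta\in\bbP^1(K)$, let $A_\delta\subset A$ be the elliptic subgroup of slope $\delta$, so that $A_0=E^*\times0$ and $A_\infty=0\times E$. The strict transform $L_\delta\cong\bbP^1$ of $A_\delta/\{\pm1\}$ in $Y$ will be called a \emph{line}. It meets $\Theta$ transversally at the point of slope $\delta$. For $\varepsilon\neq\delta$, let $n(\delta,\varepsilon)$ be the order of $A_\delta\cap A_\varepsilon$. If $\fr\nmid\ell$ is a prime of $\cO$, this group has non-zero $\fr$-part exactly when $\delta\equiv\varepsilon$ in $\bbP^1(\cO/\fr)$. Its $2$-torsion has order $1$ or $4$, and accordingly
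\begin{equation}\label{eq:int}
2\,L_\delta\cdot L_\varepsilon=n(\delta,\varepsilon)-1\quad\textrm{or}\quad n(\delta,\varepsilon)-4.
\end{equation}

\begin{definition}
Let $\fq\in\{(\alpha),(\bar\alpha)\}$. A \emph{triangle} of type $\fq$ is a triple $(\Theta,L_\delta,L_{\delta'})$ with $A_\delta\cap A_{\delta'}\cong\cO/\fq$. A \emph{rotation} of it is an automorphism of $Y$ that sends $\Theta\mapsto L_\delta\mapsto L_{\delta'}\mapsto\Theta$ and acts by translations on the fibres of $|\Theta+L_\delta+L_{\delta'}|$.
\end{definition}

This makes sense: by~\eqref{eq:int}, the three curves form a cycle of $(-2)$-curves, so they make up a fibre of type $I_3$ of a genus one fibration $Y\to\bbP^1$.

\begin{lemma}\label{lem:triangle}
For each $\delta$ and each $\fq$ there is a triangle $(\Theta,L_\delta,L_{\delta'})$ of type $\fq$. Every triangle has a rotation.
\end{lemma}

\begin{proof}
Let $\Lambda_\delta\subset\Lambda$ be the lattice of $A_\delta$. We check locally that it is a direct summand of the $\cO^*$-module $\Lambda$. This is clear away from $\ell$. At $\ell$, choose a vector $(a,b)\in\cO^2$ of slope $\delta$ which is not divisible by $\ell$. The localisation of $\Lambda_\delta$ projects isomorphically onto the first factor of $\Lambda$ if $\ell\nmid a$, and onto the second if $\ell\mid a$. So $\Lambda=\Lambda_\delta\oplus M$ for some $M$. Choose a homomorphism $(\fq\cap\cO^*)M\to\Lambda_\delta$ that does not extend to $M$. Its graph is $\Lambda_{\delta'}$ for some $\delta'$, and $\Lambda/(\Lambda_\delta+\Lambda_{\delta'})\cong\cO/\fq$.

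For a divisor $D$ on $Y$, let $\deg D$ be its degree on the fibres, and put $c(D)=D\cdot L_\delta-D\cdot L_{\delta'}\in\bbZ/3\bbZ$. If $\deg D=0$, then translation by $D$ is an automorphism of $Y$ which turns the triangle through $c(D)$ steps. For $\varepsilon\ne\delta,\delta'$, formula~\eqref{eq:int} gives
\[2\deg L_\varepsilon\equiv n(\delta,\varepsilon)+n(\delta',\varepsilon),\qquad 2c(L_\varepsilon)\equiv n(\delta,\varepsilon)-n(\delta',\varepsilon)\pmod3.\]
The slopes $\delta,\delta'$ agree modulo $\fq$ and differ modulo $\bar\fq$. Choose $\varepsilon\equiv\delta$ and $\varepsilon'\equiv\delta'$ modulo $\bar\fq$, both different from $\delta$ modulo $\fq$. Then $c(L_\varepsilon)\equiv-\deg L_\varepsilon\not\equiv0$ and $c(L_{\varepsilon'})\equiv\deg L_{\varepsilon'}\not\equiv0$. So $D=(\deg L_{\varepsilon'})L_\varepsilon-(\deg L_\varepsilon)L_{\varepsilon'}$ has degree $0$ and $c(D)\neq0$. Translation by $D$ or $-D$ is a rotation.
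\end{proof}

We need one more automorphism. Write $E^*\colon y_1^2=f_1(x_1)$ and $E\colon y_2^2=f_2(x_2)$. The function $t=y_1/y_2$ defines Inose's genus one fibration on $Y$, whose fibres are the plane cubics
\begin{equation}\label{eq:Inose}
f_1(x_1)=t^2f_2(x_2).
\end{equation}
Index the roots $a_i$ of $f_1$ and $b_i$ of $f_2$ by $\bbZ/3\bbZ$, so that the Galois group acts by simultaneous shifts. If $E^*=E$, take $f_1=f_2$ and $b_i=a_{i+1}$. The points $P_{ij}=(a_i,b_j)$ lie on every cubic. They give sections which are exceptional curves $\Theta_{ij}$. Let $\iota$ be translation by the class of a plane line minus $P_{00}+P_{11}+P_{22}$. The line $L_0$ is the only component of multiplicity $3$ in the fibre $t=0$, so $\iota(L_0)=L_0$.

\begin{definition}
Let $G\subset\Aut(Y)$ be generated by $\Aut(A)$, the rotations and $\iota$. Let $\cC$ be the set of curves $g(\Theta)$ with $g\in G$. For a finite place $v$ of $k$, let $\Omega_v(Y)$ be the closure of $\bigcup_{C\in\cC}C(k_v)$ in $Y(k_v)$.
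\end{definition}

The set $\Omega_v(Y)$ is $G$-stable, and $\cC$ contains every line by Lemma~\ref{lem:triangle}.

\subsection{Reduction}\label{sec:red}

Let $v\nmid 2$ be a finite place of $k$, with $v\neq\lambda$ if $Y=X'$, and let $\fp$ be the prime of $\cO$ below $v$. After a quadratic twist if $v\mid11$, which does not change $Y$, the surface $A$ has good reduction. Blowing up the $2$-torsion of the abelian scheme and dividing by $-1$ gives a smooth projective model $\cY$ of $Y$, on which $\Aut(A)$ acts. For $Y=X$ the model is defined over $\cO_\fp$. Since each $A_\delta$ is a direct factor of $A$, the lines have smooth reductions. We use the same names for curves and their reductions, and write $\bar z$ for the reduction of a point $z$.

The isogeny $E^*\to E$ identifies the two formal groups. Choose a formal parameter on which $-1$ acts by a sign, and call it $x$ on the first factor and $y$ on the second. Then
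\[s=x^2,\qquad u=y/x\]
are coordinates on $\cY$ along the part of $\Theta$ with finite slope. The curves $\Theta$ and $L_0$ are given by $s=0$ and $u=0$. The regular $2$-form of $\cY$ is a constant times $(1+O(s))\,ds\wedge du$.

\begin{lemma}\label{lem:cover}
A closed point of the special fibre lies on a line, unless it lies on an exceptional curve and has slope outside $\bbP^1(\cO/\fp)$.
\end{lemma}

\begin{proof}
Every closed point of the reduction of $A$ lifts to a torsion point, that is, to an element of $K^2/\Lambda$. This lies on some $A_\delta$. For a point of $\Theta_T$ with slope in $\bbP^1(\cO/\fp)$, choose $\delta$ with this reduction modulo $\fp$ and with $T\in A_\delta$. The latter is a condition on $\delta$ modulo $2$.
\end{proof}

\begin{lemma}\label{lem:regular}
A triangle of type $\fq\ne\fp$ reduces to a cycle of three curves, and its fibration extends to $\cY$. Its rotations and their inverses are regular on a neighbourhood of the reduced triangle in $\cY$.
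\end{lemma}

\begin{proof}
The reduced lines cross $\Theta$ at distinct points and have intersection number $1$. So the three curves form an $I_3$ fibre on the special fibre. The corresponding line bundle has $h^0=2$ on both fibres of $\cY$ and has no base points, so it defines a morphism from $\cY$ to the relative projective line.

Let $\cY_0$ be the pullback of $\cY$ to the two-dimensional local ring of the closed point below the reduced triangle. A rotation $\tau$ is an automorphism of $\cY_0$ away from the closed fibre. This is clear in characteristic zero, and the one remaining fibre is a smooth genus one curve, over which translations extend. The closed fibre has codimension $2$ in the regular scheme $\cY_0$. Hence, for an ample line bundle $\mathcal H$, the bundle $\tau^*\mathcal H$ extends to $\cY_0$, and $\tau$ identifies the section rings of the two bundles. The degrees of $\tau^*\mathcal H$ on the three components of the closed fibre can be computed in characteristic zero and are positive. So $\tau^*\mathcal H$ is ample and $\tau$ extends to an automorphism of $\cY_0$.
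\end{proof}

Fix a triangle $(\Theta,L_0,L_{\delta'})$ of type $\fq\ne\fp$ and a rotation $\tau$. Let $\gamma(P,Q)$ be $(P+Q,Q)$ if $Y=X$, and $(P+\ell Q,Q)$ if $Y=X'$. Put
\[\eta=\tau^{-1}\gamma\tau.\]
Then $\eta$ is regular along the reduction of $\Theta$, fixes $\Theta$ pointwise and preserves the $2$-form. The derivative along $\Theta$ of any such automorphism is unipotent, so
\begin{equation}\label{eq:shear}
s\mapsto s+O(s^2),\qquad u\mapsto u+c(u)s+O(s^2).
\end{equation}
Here $c$ is a homomorphism from the normal bundle of $\Theta$ to its tangent bundle, in other words a binary quartic. Composition adds these quartics, and conjugation by matrices of determinant $1$ acts on them in the usual way. Let $c_0$ be the reduction of the quartic of $\eta$.

\begin{lemma}\label{lem:quartic}
The quartic $c_0$ has four simple zeros, and the double cover of $\Theta$ branched at them is geometrically the reduction of $E^*$. The origin lies above $u=\delta'$ and a point of order $3$ lies above $u=0$.
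\end{lemma}

\begin{proof}
On the special fibre, the derivative of $\gamma$ is non-trivial at the points of $L_0$ off the exceptional curves. It is trivial at the four points where $L_0$ crosses an exceptional curve, because that curve is $\gamma$-stable. These are the branch points of $E^*\to L_0$. Finally, $\tau$ sends $\Theta\cap L_{\delta'}$ to $L_0\cap\Theta$, and $\Theta\cap L_0$ to $L_0\cap L_{\delta'}$.
\end{proof}

\section{Simultaneous approximation}\label{sec:indep}

Let $S$ be a finite set of finite places of $k$ and let $Z$ be the closure of $Y(k)$ in $\prod_{v\in S}Y(k_v)$. Call a point of $Y(k_v)$ \emph{general} if its image in the scheme $Y_k$ is the generic point of $Y_k$ or of a curve in $\cC$. This notion is $G$-invariant. General points are dense in $Y(k_v)$ and in $C(k_v)$ for each $C\in\cC$.

\begin{proposition}\label{prop:indep}
Let $S=S_1\sqcup S_2$ and let $z\in\prod_{v\in S_1}Y(k_v)$ have general coordinates. If $Z$ contains $\{z\}\times\prod_{v\in S_2}\Theta(k_v)$, then it contains $\{z\}\times\prod_{v\in S_2}\Omega_v(Y)$. In particular, $Z\supset\prod_{v\in S}\Omega_v(Y)$.
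\end{proposition}

We will change the curve at one place at a time. Fix $v\in S$. For $C,C'\in\cC$, write $C\Rightarrow C'$ if
\[C(k_v)\times\{z\}\subset Z\quad\textrm{implies}\quad C'(k_v)\times\{z\}\subset Z\]
for every $z\in\prod_{w\in S\setminus\{v\}}Y(k_w)$ with general coordinates. This relation is transitive and $G$-invariant. Note that if $\gamma\in\Delta(\ell)$ is unipotent, then $\gamma^{m!}z\to z$ as $m\to\infty$, because the groups of local points on the twists of $A$ are profinite. (On $\Theta$ this is clear from the action on slopes.)

\begin{lemma}\label{lem:sweep}
Let $(\Theta,L_\delta,L_{\delta'})$ be a triangle. If $\varepsilon\neq\delta$ is sufficiently close to $\delta$ in $\bbP^1(k_v)$, then $L_\varepsilon\Rightarrow L_{\delta'}$.
\end{lemma}

\begin{proof}
Let $D$ be three times a horizontal curve over $k$ for the fibration of the triangle, and let $n=\deg D$. For $j\in\bbZ$, the formula $\mu_j(P)=P+j(nP-D)$ defines a self-map over $k$ of the union of the smooth fibres. It preserves the set of points of $Z$ all of whose coordinates lie on smooth fibres.

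Let $t$ be a coordinate on the base that vanishes at the triangle. Work over a small disc around $t=0$ in $k_v$, with a local section through $\Theta$ as origin. The $I_3$ fibre is split. So Tate's uniformisation, applied over the ring of convergent power series in $t$, identifies the fibre above $t\neq0$ with $k_v^\times/q(t)^\bbZ$, where $q$ vanishes to order $3$. As $t\to0$, the point with parameter $\zeta$ converges to a point of $\Theta$ if $\zeta$ converges in $k_v^\times$. After inverting the parameter if necessary, it converges to a point of $L_{\delta'}$ if $\zeta/t$ converges in $k_v^\times$. In each case the limit is a coordinate on the component, taking the values $0$ and $\infty$ at the nodes.

The fibrewise sum of $D$ passes through $\Theta$, so it is given by an analytic function $b(t)$ with $b(0)\ne0$. Thus $\mu_j(\zeta)=\zeta(\zeta^n/b(t))^j$. The branch of $L_\varepsilon$ through $\Theta$ is also given by an analytic function $\zeta(t)$ with $\zeta(0)\neq0$. As $\varepsilon\to\delta$, the value $\zeta(0)$ tends to $0$ or $\infty$. So $\rho=\zeta(0)^n/b(0)$ is not a unit when $\varepsilon$ is close to $\delta$.

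Suppose that $L_\varepsilon(k_v)\times\{z\}\subset Z$, and suppose first that each $z_w$ lies on a smooth fibre. Let $\xi\in k_v^\times$. Take $j=\pm m!$ with $m\to\infty$, the sign being chosen so that $\rho^j\to0$, and put $t_j=\zeta(0)\rho^j/\xi$. Then
\[\mu_j(\zeta(t_j))/t_j=\xi\,(1+O(t_j))\to\xi.\]
At the other places $\mu_j(z_w)\to z_w$, because $j\to0$ in $\hat\bbZ$. Since $Z$ is closed and $\xi$ is arbitrary, $L_{\delta'}(k_v)\times\{z\}\subset Z$.

For arbitrary $z$, write $L_\varepsilon=g(\Theta)$ with $g\in G$. Consider the finitely many curves $C\neq\Theta$ in $\cC$ on which some $g^{-1}z_w$ lies. They are not exceptional, since they are defined over $k$. So we can choose a slope $\theta$ such that none of them is contracted by $Y\to(A/A_\theta)/\{\pm1\}$. A non-trivial unipotent $\gamma\in\Delta(\ell)$ fixing $A_\theta$ acts on this fibration by a translation of infinite order. Hence the curves $\gamma^m(C)$ are pairwise distinct for each such $C$. It follows that, for large $m$, every coordinate of $z_m=g\gamma^{m!}g^{-1}z$ lies on a smooth fibre of the fibration of the triangle. (The coordinates on $L_\varepsilon$ cause no difficulty, as $L_\varepsilon$ is horizontal.) Since $g\gamma g^{-1}$ preserves $L_\varepsilon$, we have $L_\varepsilon(k_v)\times\{z_m\}\subset Z$. Apply the previous case and let $m\to\infty$.
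\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:indep}]
Take a triangle $(\Theta,L_\delta,L_{\delta'})$ and a unipotent $\gamma\in\Delta(\ell)$ that moves $\delta$. If $L_\delta(k_v)\times\{z\}\subset Z$, apply $\gamma^{m!}$ and then Lemma~\ref{lem:sweep} with $\varepsilon=\gamma^{m!}\delta$. This gives $L_{\delta'}(k_v)\times\{\gamma^{m!}z\}\subset Z$ for large $m$. In the limit, $L_\delta\Rightarrow L_{\delta'}$. Applying a rotation gives $L_{\delta'}\Rightarrow\Theta\Rightarrow L_\delta$.

Thus $\Theta$ and all lines belong to one class for the equivalence relation $\Leftrightarrow$. The group $G$ permutes the classes. Each generator of $G$ takes some member of this class to a member of it, so the class is all of $\cC$. Since general points are dense on each curve, we may now replace the factors $\Theta(k_v)$ one at a time by $C_v(k_v)$, for any $C_v\in\cC$. Taking closures gives the first assertion. The second follows by taking $S_1=\emptyset$ and using weak approximation on $\Theta\cong\bbP^1_k$.
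\end{proof}

\section{Local points away from $\ell$}\label{sec:tame}

Let $v\neq\lambda$ be a finite place of $k$, lying above $\fp=(\varpi)\subset\cO$ and the rational prime $p$. Put $F=k_v$ and let $\kappa$ be its residue field. By Lemma~\ref{lem:split}, $\varpi$ is a uniformiser of $F$.

\subsection{The case of $p$ inert in $K/\bbQ$}

This case includes $p=2$.

\begin{lemma}\label{lem:inert}
If $p$ is inert in $K$, then $\Omega_v(X)=X(F)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:split}, $F=K_\fp$. So the profinite $\cO$-module $M=E^d(F)$ has a submodule of finite index isomorphic to $\cO_\fp$. For a prime $\fr$ of $\cO$, this gives $|M/\fr M|=|M[\fr]|\cdot|\cO_\fp/\fr\cO_\fp|$. Moreover $M[\fp]=0$, because inertia acts on $E[\fp]$ through a character of order $p^2-1>2$. Hence each $M/\fr M$ has dimension at most $1$ over $\cO/\fr$, and $M$ has a dense submodule of the form $\cO R$. The points $[aR,bR]$ with $a,b\in\cO$ lie on lines, and the lemma follows.
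\end{proof}

\subsection{The case of $p$ split or ramified in $K/\bbQ$}

Now $p$ is odd and $\cO/\fp=\bbF_p$. If $p=11$, we assume that $Y=X$. We use the notation of Section~\ref{sec:red}, and write $\bar\jmath\in\kappa$ for the reduction of $j(E^*)$.

\begin{lemma}\label{lem:escape}
Suppose that $Y=X'$ or $p=11$. Then the $G$-orbit of any $z\in Y(F)$ contains a point whose reduction lies on $\Theta$.
\end{lemma}

\begin{proof}
If $\bar z$ lies on a line, use Lemmas~\ref{lem:triangle} and~\ref{lem:regular}. By Lemma~\ref{lem:cover}, the remaining case is that $\bar z\in\Theta_T$ with $T\neq0$ and the slope of $\bar z$ is not in $\bbP^1(\bbF_p)$. The group $\Delta(\ell)$ is transitive on $A[2]\setminus\{0\}$, so we may assume that $\Theta_T=\Theta_{00}$. The function $t$ in~\eqref{eq:Inose} is a coordinate on $\Theta_{00}$, with its zero and pole at the slopes $\infty$ and $0$. The orbit of $\bar z$ under $\Delta(2\ell)$, which acts through $\mathrm{PSL}_2(\bbF_p)$, therefore gives at least $p(p-1)$ values $\bar t\in\kappa^\times$.

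For $\bar t\in\kappa^\times$, a linear component of the reduced cubic~\eqref{eq:Inose} passes through three of the $P_{ij}$. It is the graph of an affine map taking the roots of $f_1$ to those of $f_2$. If $Y=X'$, there is no such map, by~\eqref{eq:Deuring}. If $p=11$, then $\bar\jmath\ne0$, so there are at most two such maps and none has order $3$. Each of them determines $\bar t^{\,2}$. In both cases the reductions of $P_{00},P_{11},P_{22}$ are not collinear.

Suppose that the reduced cubic is geometrically irreducible. The point $z$ reduces to its smooth point $P_{00}$, so $\iota(z)$ reduces to the third point of the cubic on the chord $P_{11}P_{22}$. This is one of the $P_{ij}$ only if the chord is tangent at $P_{11}$ or $P_{22}$, and each of these conditions determines $\bar t^{\,2}$. Otherwise $\iota(z)$ reduces either to $\Theta$ or to a point on no exceptional curve, and we are done. We have excluded at most $4$ values of $\bar t$ if $Y=X'$, and at most $8$ if $p=11$. This is fewer than $p(p-1)$.
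\end{proof}

\begin{proposition}\label{prop:disc}
Let $\bar z\in\Theta(\kappa)$ have slope $\bar u$ and let $U\subset Y(F)$ be its residue disc. If $\kappa=\bbF_p(\bar u,\bar\jmath)$, or if $p=11$, then $U\subset\Omega_v(Y)$.
\end{proposition}

For the proof we may move $\bar z$ by $\Delta(\ell)$. Thus we assume that either $\bar u=0$ or $\bar u\notin\bbP^1(\bbF_p)$, and that $c_0(\bar u)\neq0$. This is possible by Lemma~\ref{lem:quartic}, since orbits outside $\bbP^1(\bbF_p)$ have at least six points. Let $H$ be the group of elements of $G$ that induce automorphisms of the local ring of $\cY$ at $\bar z$. It acts on $U$ by isometries, and linearly on the tangent space $W\cong\kappa^2$ of the special fibre at $\bar z$.

\begin{lemma}\label{lem:irred}
In a suitable basis of $W$, the image of $H$ contains $\SL_2(\bbF_p)$. If $\kappa=\bbF_p(\bar u,\bar\jmath)$, then the only $H$-stable additive subgroups of $W$ are $0$ and $W$.
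\end{lemma}

\begin{proof}
Since $c_0(\bar u)\neq0$, the point $\tau(\bar z)$ comes from a point $R$ of the reduction of $A$ with $2R\neq0$. The reduction has no non-zero $\fp$-torsion points, so $R$ is fixed by $\Delta(\fn)$ for some $\fn\subset\ell\cO$ prime to $\fp$. Then $\tau^{-1}\Delta(\fn)\tau\subset H$ acts on $W$ as $\SL_2(\bbF_p)$, in a basis $e_1,e_2$ with $e_1$ tangent to $\Theta$.

A non-zero $H$-stable subgroup therefore has the form $Ve_1\oplus Ve_2$ with $0\neq V\subset\kappa$. It is enough to show that the subfield $\kappa_1=\{a\in\kappa\mid aV\subset V\}$ contains $\bar u$ and $\bar\jmath$. Let $\cQ$ be the additive group generated by the $\SL_2(\bbF_p)$-translates of $c_0$. By~\eqref{eq:shear}, there is a constant $\rho\ne0$ such that, for each $c\in\cQ$, some element of $H$ fixes $e_1$ and sends $e_2$ to $e_2+\rho c(\bar u)e_1$. So $\rho c(\bar u)\in\kappa_1$ for all $c\in\cQ$.

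Change the coordinate $u$ by an element of $\SL_2(\bbF_p)$ fixing $0$, so that $\delta'$ reduces to $\infty$. Then $c_0$ is a cubic polynomial. Let $b$ be its coefficient of $u^3$ if $p\geq5$, and its coefficient of $u^2$ if $p=3$. We have $b\neq0$; for $p=3$ this holds because $E^*$ has ordinary reduction. The third, respectively second, finite difference of $c_0$ under $u\mapsto u+1$ shows that $\cQ$ contains the constant $b$. Hence it contains $b(u+i)^4$ for all $i\in\bbF_p$. Thus $\kappa_1$ contains all $(\bar u+i)^4$, and all $c(\bar u)/b$ with $c\in\cQ$.

If $p\ge5$, a third difference gives $\bar u\in\kappa_1$. If $p=3$, we find that $\bar u+\bar u^3$ and $\bar u\cdot\bar u^3$ lie in $\kappa_1$. So $\bar u$ has degree at most $2$ over $\kappa_1$, and $\bar u\in\kappa_1$ because $[\kappa:\bbF_3]$ is odd.

It follows that $c_0/b$ takes values in $\kappa_1$ at all finite points of the $\SL_2(\bbF_p)$-orbit of $\bar u$. Unless $p=3$ and $\bar u=0$, there are at least four such points, and interpolation gives $c_0/b\in\kappa_1[u]$. In the remaining case, $u=0$ is the abscissa of a point of order $3$ in characteristic $3$, so $c_0/b=a_1u^3+(u+a_2)^2$ for some $a_1,a_2\in\kappa$. The value at $0$ gives $a_2^2\in\kappa_1$, whence $a_2\in\kappa_1$ since the degree is odd. The value at $1$ then gives $a_1\in\kappa_1$. In every case $\bar\jmath\in\kappa_1$, by Lemma~\ref{lem:quartic}.
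\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:disc}]
For $n\geq1$, let $\gamma_n(P,Q)=(P,Q+\ell\varpi^nP)$. This lies in $H$, preserves $s$ and acts on $\Theta$ by $u\mapsto u+\ell\varpi^n$. On $U$ we have $v(x)\geq1/2$. Modulo $\varpi$, the series $[\varpi](x)$ is a series in $x^p$, so $v([\varpi](x))\geq v(x)+1$. Hence $\gamma_n$ acts trivially on $U/\varpi^n$ and non-trivially on $U/\varpi^{n+1}$.

$\bullet$ Suppose that $\kappa=\bbF_p(\bar u,\bar\jmath)$. Let $H^1$ be the kernel of the action of $H$ on $W$. We show that $H^1$ is transitive on $U/\varpi^n$ for all $n\geq2$. This suffices, since $\Omega_v(Y)$ is closed and $H$-stable and meets $U$.

The group $H$ acts on $U/\varpi^2$ by affine maps. By Lemma~\ref{lem:irred}, its image contains either all translations or only the trivial one. In the second case the image embeds in $\mathrm{GL}(W)$. The element with linear part $-1$ is then central, so its unique fixed point is fixed by $H$. But $\eta$ moves every point with $s\not\equiv0\pmod{\varpi^2}$ and $\gamma_1$ moves every other point. This contradiction settles $n=2$.

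Assume the claim for $n$. If $h\in H$ is trivial on $U/\varpi^n$, then $h\in H^1$. For $z\in U$, the vector $(hz-z)/\varpi^n\in W$ is therefore additive in $h$ and depends only on $z$ modulo $\varpi^n$. Let $W_z$ be the group of these vectors. Conjugation gives $W_{gz}=gW_z$ for $g\in H$. By the transitivity of $H^1$, the group $W_z$ is independent of $z$, and so it is $H$-stable. It is non-zero because of $\gamma_n$. By Lemma~\ref{lem:irred} it equals $W$, which proves the claim for $n+1$.

$\bullet$ The remaining case is $p=11$ and $\bar u=0$. Here $F=K_\fp(\theta)$, where $\theta$ is a unit whose reduction generates $\bbF_{121}$. The disc $\tau(U)$ contains the point $L_0\cap L_{\delta'}$, which comes from a $3$-torsion point $R$ on an unramified quadratic twist of $A$ over $K_\fp$. The ramification index $2$ is less than $p-1$. So the logarithm, centred at $R$, gives coordinates $z_0+\theta z_1$ on $\tau(U)$, with $z_0,z_1\in(\varpi\cO_\fp)^2$. The lines through $R$ are linear in these coordinates. Their slopes are subject only to a congruence modulo $\fq$, so they are dense in $\bbP^1(K_\fp)$. Hence $\Omega_v(Y)$ contains every point with $z_0=0$.

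For $v(x)\geq1/2$ we now have $v([\varpi](x)-\varpi x)>v(\varpi x)$. So $\gamma_n$ acts on $U/\varpi^{n+1}$ as translation by $\varpi^n$ times a non-zero $\bbF_{11}$-rational vector. All elements of $H$ are defined over $K$. Conjugating by the group $\SL_2(\bbF_{11})$ of Lemma~\ref{lem:irred}, we obtain every $\bbF_{11}$-rational vector in this way. Doing this for $n=1,2,\dots$, we can move any point of $U$ by $H$ so that the coordinate $z_0$ of its image in $\tau(U)$ is arbitrarily small. Since $H$ acts by isometries, the point lies in $\Omega_v(Y)$.
\end{proof}

Let $\psi\colon X'\dashrightarrow X$ be the rational map induced by $E'\to E$. It is regular along the curve $\Theta\subset X'$, and maps it isomorphically onto $\Theta\subset X$.

\begin{corollary}\label{cor:tame}
If $p$ does not split in $K$, then $\Omega_v(X)=X(F)$. If $p$ splits in $K$, then $\Omega_v(X')=X'(F)$, and every point $[P,Q]\in X(F)$ lies in $\Omega_v(X)$ or in $\psi(X'(F))$.
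\end{corollary}

\begin{proof}
The two equalities follow from Lemmas~\ref{lem:inert} and~\ref{lem:escape}, Proposition~\ref{prop:disc} and~\eqref{eq:Deuring}. Let $p$ be split and let $z=[P,Q]$ with $P,Q\in E^d(F)$. Regard $P$ as a point of $E(\bar F)$, with reduction $\bar P$. If $\bar P$ has order prime to $\ell$, then $P\in\ell E^d(F)$, and so $z\in\psi(X'(F))$.

Suppose that $\ell$ divides the order of $\bar P$, and that $\bar z$ is defined over $\bbF_{p^m}\subset\kappa$. Then $\varpi^m\bar P=\pm\bar P$. Since $\ell$ is inert, this gives $\varpi^m\equiv\pm1\pmod\ell$. But $[\kappa:\bbF_p]$ is the order of $\varpi$ in $(\cO/\ell)^\times/\bbF_\ell^\times$, so $\bbF_{p^m}=\kappa$. By Lemmas~\ref{lem:cover} and~\ref{lem:regular}, the inverse of some rotation is regular at $\bar z$ and takes it to $\Theta$. This rotation is defined over $K$, so the resulting slope generates $\kappa$. Proposition~\ref{prop:disc} now gives $z\in\Omega_v(X)$.
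\end{proof}

\section{Local points at $\ell$}\label{sec:wild}

In this section $Y=X$ and $F=k_\lambda$, with normalised valuation $v$. The residue field is $\kappa=\cO/\ell$, and $e=v(\ell)=\ell+1$. We use the triangle $(\Theta,L_0,L_\alpha)$, with rotation $\tau$. By~\eqref{eq:int}, the line $L_\infty$ is a section of its fibration, and we take it as the zero section. The $F$-points of each smooth fibre form a profinite group, on which $\hat\bbZ^\times$ acts.

\begin{definition}
A \emph{move} is an element of the group generated by $\SL_2(\cO)$ and $\tau$, or multiplication by an element of $\hat\bbZ^\times$ on the smooth fibres. A subset of $X(F)$ is \emph{saturated} if it is closed, contains $L_0(F)$ and is stable under moves.
\end{definition}

Moves are invertible, so the complement of a saturated set is also stable under them. Our aim is the following result.

\begin{proposition}\label{prop:wild}
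The set $N$ is the smallest saturated subset of $X(F)$, and $\ev\colon X(F)\to\Hom(B,\bbQ/\bbZ)$ is surjective.
\end{proposition}

\begin{lemma}\label{lem:Nsat}
The set $N$ is saturated.
\end{lemma}

\begin{proof}
The map $\ev$ is locally constant, and it is constant on every curve isomorphic to $\bbP^1_F$. It vanishes on $L_0$, by~\eqref{eq:cup} with $Q$ close to $0$. Hence it vanishes on $\Theta$, on every line and on the section $\tau(L_\infty)$, which meets $L_0$ in an $F$-point. Consider an elliptic fibration such that $\ev$ vanishes on the zero section. On each smooth fibre $\ev$ is a homomorphism, because evaluation respects rational equivalence. So $N$ is stable under $\hat\bbZ^\times$ and, by continuity, under $\tau^{\pm1}$. Finally, $\SL_2(\cO)$ is generated by elementary matrices. These are translations by lines on the two fibrations $X\to E/\{\pm1\}$, whose zero sections are $L_0$ and $L_\infty$.
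\end{proof}

\subsection{A normal form}

A point of $X(F)$ has \emph{type} $(g,h)$ if it reduces to $\Theta\cap L_0$ and $g=v(s)$, $h=v(u)$ are finite. Thus $g,h\geq1$. We call the type $(1,\ell-1)$ \emph{critical}. Let $H$ now denote the group generated by the $\SL_2(\cO)$-conjugates of $\eta$. It acts by isometries on the set of points reducing to $\Theta\cap L_0$. By~\eqref{eq:shear}, it changes $s$ only by factors congruent to $1$ modulo $\lambda$.

\begin{lemma}\label{lem:shears}
Let $b\geq1$ and $j\geq0$ be integers with $\ell\nmid b+1$, and with $b\geq2$ if $j>0$. If $h=bg+je$, then any point of type $(g,h)$ can be taken by $H$ to a point with $v(s)=g$ and $v(u)>h$.
\end{lemma}

\begin{proof}
The group $H$ acts on $R=\cO_\ell[u][[s]]$. Say that $\sigma\in H$ has level $b$ if $\sigma-1$ maps $s^iR$ into $s^{i+b}R$ for all $i$. It then induces a derivation of $\kappa[u,s]$, homogeneous of degree $b$ in $s$, which we call its leading term. Leading terms of the same level add under composition. The commutator of elements of levels $b$ and $b'$ has level $b+b'$, and its leading term is the bracket of theirs.

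For $\Phi\in\kappa[u,s]$, let $\xi_\Phi=(\partial_s\Phi)\partial_u-(\partial_u\Phi)\partial_s$. An element of $H$ with quartic $c$ preserves the $2$-form, so its leading term at level $1$ is $\xi_\Phi$ with $\Phi=s^2c(u)/2$. Every quartic over $\kappa$ occurs. Indeed, finite differences of $c_0\neq0$ give a non-zero constant. Diagonal matrices then give all constants, since the fourth powers generate $\kappa$ additively. The $\SL_2(\kappa)$-translates of the constants span the quartics.

The bracket of the $\xi_\Phi$ corresponds to the Poisson bracket, for which
\[\{s^2u,s^m\}=\pm ms^{m+1},\qquad\{\{s^2u^2,s^m\},s^2\}=\pm4ms^{m+2}.\]
By induction, $\xi_{as^m}$ is a leading term for all $a\in\kappa$ and all $m\geq2$ prime to $\ell$; the second formula steps over the multiples of $\ell$. Take $m=b+1$. We obtain, for each $a\in\cO_\ell$, an element $\sigma$ of level $b$ with
\[\sigma(u)\equiv u+as^b\pmod{(\ell s^b,s^{b+1})}.\]

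Filter $R$ by giving $\ell,s,u$ the weights $e,g,0$. Then $\sigma-1$ raises weights by at least $bg$. If $b\geq2$, then $\ell bg>e+bg$. The binomial theorem and induction on $j$ then show that $\sigma^{\ell^j}-1-\ell^j(\sigma-1)$ raises weights by more than $bg+je$. So $\sigma^{\ell^j}$ changes the coordinate $u$ of our point by $a\ell^js^b$ plus terms of valuation greater than $h$. As $\cO_\ell$ surjects onto the residue field of $F$, we can choose $a$ to cancel the leading term of $u$.
\end{proof}

\begin{lemma}\label{lem:gcd}
Let $d=\gcd(g,h)$. A point of type $(g,h)$ can be taken by moves to a point of type $(d,g+h-d)$.
\end{lemma}

\begin{proof}
Let $t$ be a coordinate on the base of the extended fibration which vanishes at the triangle. At each node of the triangle, $t$ is a unit times the product of the equations of the two branches. So our point lies on a smooth fibre with $v(t)=n$, where $n=g+h$. The pullback of $\cY$ is a model of this fibre whose reduction is a cycle of three curves, with three singular points of thickness $n$. Hence the fibre has split reduction of type $I_{3n}$. Identify its component group with $\bbZ/3n\bbZ$, so that $\Theta,L_0,L_\alpha$ correspond to $0,n,2n$. For $0<i<n$, the points in the component $i$ are exactly those of type $(n-i,i)$. The rotation $\tau$ adds $n$. Since $\gcd(h,n)=d$, there is $\nu\in\hat\bbZ^\times$ with $\nu h\equiv-d\pmod n$. Multiplication by $\nu$, followed by a power of $\tau$, takes our point to the component $n-d$.
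\end{proof}

\begin{lemma}\label{lem:normal}
Let $\Psi$ be saturated and let $z\in X(F)\setminus\Psi$.
\begin{enumerate}[label=(\roman*)]
\item\label{it:crit} The point $z$ can be taken by moves to a point of critical type.
\item\label{it:class} If $\bar z\in\Theta$ has finite slope and $v(s)=1$, this can be done without changing the class of $s$ in $F^\times/F^{\times2}$.
\item\label{it:deep} If $z$ has type $(g,h)$, then $g+h\leq\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\kappa=\cO/\ell$, Lemma~\ref{lem:cover} shows that $\bar z$ lies on a line. Move this line to $L_0$ by $\SL_2(\cO)$, then to $\Theta$ by $\tau^{-1}$, and finally move the slope to $0$ by $\SL_2(\cO)$. In case~\ref{it:class} we need only the last step, which can be done by a map $(P,Q)\mapsto(P,Q+aP)$. As $\Psi$ contains $L_0(F)$ and $\Theta(F)$, the point now has a type $(g,h)$. If this type is not critical, one of the following steps applies.
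\begin{enumerate}[label=(\alph*)]
\item If $g\nmid h$, use Lemma~\ref{lem:gcd} to decrease $g$, keeping $g+h$ fixed.
\item If $h=bg$ and $\ell\nmid b+1$, use Lemma~\ref{lem:shears} with $j=0$ to increase $h$.
\item Suppose that $h=bg$ and $\ell\mid b+1$. Put $m=\gcd(g,e)$, and suppose that $m>1$ or $b>\ell-1$. Then $b'=b-e/m$ is at least $2$, and $\ell\nmid b'+1$ because $\ell\nmid e$. Since $h=b'g+(g/m)e$, Lemma~\ref{lem:shears} again increases $h$.
\item What remains is $h=(\ell-1)g$ with $g>1$ coprime to $e$. Then $g\geq3$ and $h>e$. Apply $(P,Q)\mapsto(P,Q+\ell P)$. The formal group has height $2$, so $v([\ell](x)/x)=e$ and the new type is $(g,e)$. Step (a) now applies.
\end{enumerate}
No step increases $g$, so steps (a) and (d) occur finitely often. If the process did not stop, we would obtain a point $z'\notin\Psi$ and elements $\sigma_i\in H$ such that the distance from $\sigma_iz'$ to $L_0(F)$ tends to $0$. The $\sigma_i$ are isometries, so $z'$ would be a limit of points of the sets $\sigma_i^{-1}L_0(F)\subset\Psi$. This contradiction proves~\ref{it:crit}. If $g=1$, only steps (b) and (c) occur, which proves~\ref{it:class}. Every step preserves the inequality $g+h>\ell$, which fails for the critical type. This proves~\ref{it:deep}.
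\end{proof}

\subsection{Evaluation at points of critical type}

Let $d$ be a uniformiser of $F$ and let $F'=F(\sqrt d)$. Let $V\subset E^d(F)$ be the group of points of the formal group $\hat E(\fm_{F'})$ that are negated by $\Gal(F'/F)$. The reduction of $E$ is supersingular, so $V$ has index prime to $\ell$ in $E^d(F)$. For $\varphi\in\End(E[\ell])^-$, consider the bilinear pairing
\[\beta_\varphi\colon V\times V\to\Br(F),\qquad\beta_\varphi(P,Q)=\chi_P\cup\varphi_*\chi_Q.\]

\begin{lemma}\label{lem:nonzero}
If $\varphi\neq0$, then $\beta_\varphi\neq0$.
\end{lemma}

\begin{proof}
Suppose that $\beta_\varphi=0$. By Tate duality, $V/\ell$ is its own orthogonal complement in $\mathrm H^1(F,E^d[\ell])$. So $\varphi_*$ preserves $V/\ell$, which we regard as a subspace of $\mathrm H^1(F',E[\ell])$.

The extension $F'/K_\ell$ is totally ramified of degree $2e$, which divides $\ell^2-1$. So it is cyclic, and it has a uniformiser $\pi$ on which its Galois group acts through a character $\theta$ of order $2e$. Since $2e<\ell^2-1$, the logarithm is an $\cO$-linear, Galois equivariant isomorphism $\hat E(\fm_{F'})\cong\fm_{F'}$. Hence the points $Q_j=\exp(\pi^j)$, for odd $j$ with $0<j<2e$, form a $\kappa$-basis of $V/\ell$. They are eigenvectors for the distinct characters $\theta^j$.

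The map $\varphi_*$ is semilinear for $a\mapsto a^\ell$, and $\Gal(F'/K_\ell)$ multiplies $\varphi$ by a power of $\theta$. So there is an integer $c$ such that $\varphi_*\chi_{Q_j}$ is a non-zero multiple of $\chi_{Q_{j'}}$, where $j'\equiv\ell j+c\pmod{2e}$. The map $j\mapsto j'$ is injective and has at most $\gcd(\ell-1,2e)\leq4$ fixed points. There are $\ell+1>6$ values of $j$, so we may choose $j$ such that $j$, $j'$ and $\ell$ are distinct.

Let $M=F'(E[\ell])$, which has ramification index $\ell^2-1$ over $K_\ell$. Let $M_j$ be the extension of $M$ cut out by $\chi_{Q_j}$. Since $\varphi$ is invertible, $M_j=M_{j'}$. The field $M_j$ is generated by the formal parameter $r$ of a point $R$ with $\ell R=Q_j$. The Newton polygon of $[\ell]$ shows that $v(r)=j/(2\ell^2)$, and that the parameters of non-zero $\ell$-torsion points are uniformisers of $M$. As $\ell\nmid j$, the extension $M_j/M$ is totally ramified of degree $\ell^2$. In its normalised valuation, $r$ has valuation $j(\ell-1)/2$, which is prime to $\ell$, and $\sigma r-r$ has valuation $\ell^2$ for every $\sigma\neq1$ in $\Gal(M_j/M)$. So the unique ramification break of $M_j/M$ is $\ell^2-j(\ell-1)/2$. The same calculation applies to $j'$ and gives $j=j'$, a contradiction.
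\end{proof}

\begin{lemma}\label{lem:critical}
No point of critical type lies in $N$.
\end{lemma}

\begin{proof}
Let $z$ have critical type, and take $d$ to be its coordinate $s$. Put $V_i=\{P\in V\mid v(x(P))\geq i+1/2\}$. Then $V_0=V$, each $V_i/V_{i+1}$ is one-dimensional over $\kappa$, and $V_i$ is generated by $V_i\setminus V_{i+1}$. If $P\in V_i\setminus V_{i+1}$ and $Q\in V_m\setminus V_{m+1}$ with $m>i$, then $[P,Q]$ has type $(2i+1,m-i)$. By Lemmas~\ref{lem:Nsat} and~\ref{lem:normal}\ref{it:deep}, this point lies in $N$ whenever $i+m\geq\ell$. So~\eqref{eq:cup} gives
\[\beta_\varphi(V_0,V_\ell)=\beta_\varphi(V_1,V_{\ell-1})=0\]
for all $\varphi$, and each $\beta_\varphi$ induces a pairing on $V_0/V_1\times V_{\ell-1}/V_\ell$.

By Lemma~\ref{lem:nonzero}, there are $P\in V_0\setminus V_1$ and $Q\in V$ with $[P,Q]\notin N$. By Lemma~\ref{lem:normal}\ref{it:class}, we may assume that $[P,Q]$ has critical type, that is, $Q\in V_{\ell-1}\setminus V_\ell$. Write $z=[P',Q']$. Then $P'\equiv aP\pmod{V_1}$ and $Q'\equiv bQ\pmod{V_\ell}$ for some $a,b\in\cO$ prime to $\ell$. Therefore
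\[\beta_\varphi(P',Q')=\beta_\varphi(aP,bQ)=\beta_{\bar a\varphi b}(P,Q).\]
The map $\varphi\mapsto\bar a\varphi b$ permutes $\End(E[\ell])^-$, so this is non-zero for some $\varphi$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:wild}]
The set $N$ is saturated by Lemma~\ref{lem:Nsat}. Let $\Psi$ be saturated and suppose that $z\in N\setminus\Psi$. Lemma~\ref{lem:normal}\ref{it:crit} takes $z$ to a point of critical type, which still lies in $N$. This contradicts Lemma~\ref{lem:critical}, so $N\subset\Psi$.

For the surjectivity, take $[P,Q]\notin N$. The group $B\cong\End(E[\ell])^-$ is one-dimensional over $\kappa$, and hence so is its dual. Since $\beta_\varphi(aP,Q)=\beta_{\bar a\varphi}(P,Q)$, the points $[aP,Q]$ with $a\in\cO\setminus\{0\}$ give every element of the dual.
\end{proof}

\section{Density in the Brauer--Manin set}\label{sec:proof}

We first deal with the finite places.

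\begin{proposition}\label{prop:finite}
Let $S$ be a finite set of finite places of $k$ containing $\lambda$, and put $X_S=\prod_{v\in S\setminus\{\lambda\}}X(k_v)$. Then the closure $Z$ of $X(k)$ in $X(k_\lambda)\times X_S$ contains $N\times X_S$.
\end{proposition}

\begin{proof}
Let $(z_v)_v\in X_S$ be such that each $z_v$ lies over the generic point of $X_k$. Such tuples are dense in $X_S$. Let $S_1$ be the set of $v\in S\setminus\{\lambda\}$ with $z_v\notin\Omega_v(X)$, and let $S_2=S\setminus S_1$. By Corollary~\ref{cor:tame}, for $v\in S_1$ we have $z_v=\psi(z_v')$ with $z_v'\in\Omega_v(X')$. Proposition~\ref{prop:indep} for $X'$ shows that the closure of $X'(k)$ contains $\{(z'_v)_{v\in S_1}\}\times\prod_{v\in S_2}\Theta(k_v)$. The map $\psi$ is regular at all of these points, so
\[\{(z_v)_{v\in S_1}\}\times\prod_{v\in S_2}\Theta(k_v)\subset Z.\]
Proposition~\ref{prop:indep} for $X$ allows us to replace each $\Theta(k_v)$ by $\Omega_v(X)$. It follows that $\Omega_\lambda(X)\times X_S\subset Z$.

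Now let $\Psi=\{y\in X(k_\lambda)\mid\{y\}\times X_S\subset Z\}$. This set is closed and $G$-stable, and we have just seen that it contains $L_0(k_\lambda)$. Consider the elliptic fibration of Section~\ref{sec:wild}. Let $y\in\Psi$ lie on a smooth fibre, let $\nu\in\hat\bbZ^\times$, and let $z\in X_S$ have all its coordinates on smooth fibres. Then $(y,\nu^{-1}z)\in Z$. Multiplying on the fibres by integers that tend to $\nu$ gives $(\nu y,z)\in Z$. Such $z$ are dense in $X_S$, so $\nu y\in\Psi$. Thus $\Psi$ is saturated, and $N\subset\Psi$ by Proposition~\ref{prop:wild}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:closure}]
Part~\eqref{it:surj} is contained in Proposition~\ref{prop:wild}. By Lemma~\ref{lem:zero} and~\eqref{eq:BM}, part~\eqref{it:closure} will follow once we have added the infinite places to Proposition~\ref{prop:finite}.

Let $U$ be a non-empty open subset of $N\times X_S$. Choose a prime $\fr$ of $K$ that splits completely in $k$ and lies below no place of $S$. Apply Proposition~\ref{prop:finite} with the places above $\fr$ added to $S$. This gives $d\in k^\times$ and non-torsion points $P,Q\in E^d(k)$ such that $[P,Q]\in U$ and $d$ has odd valuation at exactly one place above $\fr$. There is an integer $m\geq1$ such that $[aP,bQ]\in U$ for all $a,b\in1+m\cO$.

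Fix an embedding $\bar k\subset\bbC$. The infinite places of $k$ are then indexed by $\sigma\in\Gal(k/K)$. The elements $\sigma d$ are distinct modulo squares, so $\Gal(\bar k/k)$ acts on the points $\sigma P\in E^{\sigma d}(k)\subset E(\bar k)$ through distinct quadratic characters. These points are therefore linearly independent over $\cO$. A non-trivial character of $\prod_\sigma E(\bbC)=(\bbC/\cO)^{\ell+1}$ vanishing on $m\cO\cdot(\sigma P)_\sigma$ would give an $\cO$-linear relation between them. Hence $m\cO\cdot(\sigma P)_\sigma$ is dense in $\prod_\sigma E(\bbC)$, and the same holds for $Q$. So the points $[aP,bQ]$ with $a,b\in1+m\cO$ lie in $U$ and are dense in $\prod_{v\mid\infty}X(k_v)$. This completes the proof of Theorem~\ref{thm:closure}, and with it that of Theorem~\ref{thm:main}.
\end{proof}

\end{document}
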